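\documentclass[a4paper,11pt,twoside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\D}{{\rm D}}
\newcommand{\pD}{{}^{p}{\rm D}}
\newcommand{\Per}{\mathbf{Per}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\RHom}{R{\mathcal H}om}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\Spf}{{\rm Spf}}
\newcommand{\Def}{{\rm Def}}
\newcommand{\Supp}{{\rm Supp}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\td}{{\rm td}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\spe}{{\rm sp}}
\newcommand{\KG}{{\rm K}_0}
\newcommand{\Knum}{{\rm K}_{\rm num}}
\newcommand{\ke}{{\mathcal E}}
\newcommand{\kh}{{\mathcal H}}
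\newcommand{\ko}{{\mathcal O}}
\newcommand{\kp}{{\mathcal P}}
\newcommand{\kx}{{\mathcal X}}
\newcommand{\ky}{{\mathcal Y}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fY}{{\mathfrak Y}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\renewcommand{\cong}{\simeq}

\begin{document}

\title[Stability conditions on hyperk\"ahler manifolds]
{Stability conditions on very general hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Bridgeland stability conditions on the very general,
hence non-algebraic, hyperk\"ahler manifold of any dimension and any
deformation type with $b_2\geq5$. The heart is the category of
perverse coherent sheaves of middle perversity and the central charge
is given by the Riemann--Roch formula.

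The main step is a linear inequality for the Chern character of a
perverse coherent sheaf that deforms with the manifold. It is proved
on the general fibre of a formal deformation of a nearby projective
manifold.
\end{abstract}

\keywords{Stability conditions, deformations, hyperk\"ahler manifolds}
\subjclass[2020]{14F08, 14J42, 32G05}

\maketitle

\section{Introduction}

Let $X$ be a hyperk\"ahler manifold, i.e.\ a simply connected compact
K\"ahler manifold such that $H^0(X,\Omega_X^2)$ is spanned by a
symplectic form. We write $2n$ for its dimension, $q$ for the
Beauville--Bogomolov form and $\Db(X)$ for the bounded derived
category of $\ko_X$-modules with coherent cohomology. The projective
deformations of $X$ lie on a countable union of hypersurfaces in the
Kuranishi space $\Def(X)$. A very general deformation has no
non-trivial line bundle at all.

The first question about Bridgeland's stability conditions \cite{Br}
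is whether they exist. For smooth projective varieties this was
recently settled by Li \cite{Li}, building on work of Liu \cite{Liu}
and Polishchuk \cite{Po}. The construction was extended to projective
families in \cite{LLL}. Stability conditions on the very general
members of polarized families of ${\rm K3}^{[n]}$ and Kummer type can
also be obtained by deformation, see the survey \cite{BMS}. All these
results concern projective manifolds.

Without a polarization, the basic examples are the generic K3
surfaces of Huybrechts, Macr\`i and Stellari \cite{HMS1} and the
generic complex tori of Meinhardt \cite{Me}. In both cases only the
rank and the top Chern class of a sheaf play a role. On a very general
hyperk\"ahler manifold of higher dimension one has to control
$\ch_2,\ch_4,\ldots,\ch_{2n}$ simultaneously and in all ranks. There
may be subvarieties of positive dimension, and there are no hyperplane
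sections to restrict to. The purpose of this paper is to solve the
existence problem for these manifolds. No information on the
deformation type is used, apart from the inequality $b_2\geq5$, which
holds in all known examples.

\medskip

To state the result, let $\DD:=\RHom(-,\omega_Y[\dim Y])$ be the
duality functor of a compact complex manifold $Y$. We call
$E\in\Db(Y)$ \emph{perverse} if
\begin{equation}\label{eq:perv}
\dim\Supp\,\kh^{-i}(E)\leq 2i\quad\text{and}\quad
\dim\Supp\,\kh^{-i}(\DD E)\leq 2i\quad\text{for all }i\in\ZZ,
\end{equation}
where $\dim\emptyset=-\infty$. The perverse objects form a full
subcategory $\Per(Y)\subset\Db(Y)$. For example, $\Per(X)$ contains
the skyscraper sheaves $\ko_x$ and the shifts $F[n]$ of all vector
bundles $F$. A point of a complex manifold is \emph{very general} if
it lies outside a countable union of locally closed complex
submanifolds of positive codimension.

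\begin{thm}\label{thm:main}
Let $X$ be a very general fibre of the Kuranishi family of a
hyperk\"ahler manifold with $b_2\geq5$. Then $\Per(X)$ is of finite
length and is the heart of a bounded $t$-structure on $\Db(X)$. There
is a constant $s_0$ such that, for every K\"ahler class $\omega$ with
$q(\omega)\geq s_0$, this heart and the central charge
$$Z_\omega(E):=-\int_Xe^{-i\omega}\,\ch(E)\,\td(X)$$
define a stability condition for which all skyscraper sheaves are
stable. The support property holds with respect to a lattice that
surjects onto the numerical Grothendieck group of $X$.
\end{thm}

The central charge $Z_\omega$ turns out to be real, and Remark
\ref{rem:nondeg} gives non-real ones with the same heart. The theorem
is proved as Theorem \ref{thm:lattice}, which also allows a
N\'eron--Severi lattice orthogonal to a K\"ahler class. Two of the
intermediate results do not need any genericity assumption.

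\smallskip

(A) $\;$ A stability condition on a smooth projective variety induces
one on the general fibre of any formal deformation, algebraizable or
not (Proposition \ref{prop:deform}). The proof is Langton's method
\cite{La}, which was adapted to stability conditions in
\cite{AP,BLMNPS}. The principle that stability passes from the special
to the general fibre is not new. It underlies the deformation results
of Li, Macr\`i, Perry, Stellari and Zhao (see \cite{BMS}) and is part
of the programme of Haiden, Katzarkov, Kontsevich and Pandit
\cite{HKKP}. We prove the version that is needed here.

(B) $\;$ On any hyperk\"ahler manifold with $b_2\geq5$, the perverse
objects that extend to the Kuranishi family satisfy a linear
inequality of Bogomolov--Gieseker type which involves all even Chern
characters (Theorem \ref{thm:ineq}). Its constants do not depend on
the object.

\smallskip

The difficulty in (B) is uniformity. A given object $E$ extends only
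over a small open subset of $\Def(X)$. This subset contains projective
manifolds, but their degrees are unbounded as $E$ varies, so that
\cite{Li} does not provide uniform constants. We therefore apply (A)
twice. The first application starts from one fixed manifold of maximal
Picard rank and moves along polarized families. It yields projective
manifolds arbitrarily close to $X$ which all inherit the same
constants. The second one moves from such a manifold in a
non-algebraic direction. On that general fibre the central charge is
real, so phases cannot change with the volume. They can then be
computed in the large volume limit, where every perverse object has
phase one.

We do not treat every hyperk\"ahler manifold. The argument says nothing
about objects that do not deform with $X$, and the exceptional subset
of $\Def(X)$ and the constant $s_0$ are not made explicit.

\medskip

The paper is organized as follows. Section \ref{sect:general} proves
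(A) and extracts from \cite{Li,LLL} the properties of the large volume
limit that pass to a general fibre. In Section \ref{sect:HK} we prove
(B) and deduce Theorem \ref{thm:main}. The Appendix contains two facts
on compact complex manifolds: the existence of the perverse
$t$-structure and the extension of complexes from a very general
fibre.

\bigskip

\noindent{\bf Notation.} We put $R:=\CC[[t]]$ and $K:=\CC((t))$.
Restrictions and tensor products of complexes are derived. We write
$\KG$ for Grothendieck groups and $\Knum$ for their quotients by the
kernel of the Euler form $\chi$. On a complex manifold, $\ch$ is the
topological Chern character. For $p=\sum c_jx^j$ and $a>0$ we set
$\|p\|_a:=\sum|c_j|a^j$.

A \emph{stability condition} $\sigma=(Z,\kp)$ is always taken with
respect to a homomorphism $v$ from the Grothendieck group to a lattice
of finite rank, through which $Z$ factors. It is required to have the
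\emph{support property}: $\|v(A)\|\leq C|Z(A)|$ for some $C$ and all
semistable $A$. The largest and smallest phases of the
Harder--Narasimhan factors $A_i$ of an object $E$ are $\phi^+(E)$ and
$\phi^-(E)$, and $m(E):=\sum|Z(A_i)|$ is its mass. For an exact
triangle $E'\to E\to E''$ one has $m(E)\leq m(E')+m(E'')$, see
\cite[Prop.\ 3.3]{Ik}.

\section{Stability conditions on the general fibre}\label{sect:general}

All varieties in this section are algebraic. We first transport a
single stability condition to the general fibre, and then a family of
stability conditions that tends to the large volume limit.

\subsection{Models and their reductions}\label{subsec:models}
Let $\fY\to\Spf(R)$ be a formal deformation of a smooth complex
projective variety $Y$. Denote by $\fY_m$ its truncation of order $m$
and by $\iota:Y\hookrightarrow\fY$ the inclusion. We use the derived
category of the general fibre as defined in \cite{HMS2}. Thus
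$\Db(\fY)$ consists of the bounded complexes of $\ko_\fY$-modules with
coherent cohomology, all of which are perfect, and $\Db(\fY_K)$ is its
Verdier quotient by the complexes with $R$-torsion cohomology. An
object $E\in\Db(\fY)$ has a \emph{reduction} $E_0:=\iota^*E$ and an
image $E_K\in\Db(\fY_K)$. We call $E$ a \emph{model} of any object
isomorphic to $E_K$.

By \cite[Prop.\ 2.9, Prop.\ 2.10, Lemma 3.1]{HMS2}, the $R$-module
$\Hom(E,F)$ is finitely generated, one has
$\Hom(E_K,F_K)\cong\Hom(E,F)\otimes_RK$, and there is an exact sequence
$$0\to\Hom(E,F)/t\to\Hom(E_0,F_0)\to
\{f\in\Hom(E,F[1])\mid tf=0\}\to0.$$
Nakayama's lemma then shows that
\begin{equation}\label{eq:homvan}
\Hom(E_0,F_0)=0\ \Longrightarrow\ \Hom(E_K,F_K)=0.
\end{equation}
If $\Ext^{-1}(E_0,E_0)=0$, the sequence for $F=E[-1]$ shows that
$\Hom(E,E)$ is torsion free. Hence
\begin{equation}\label{eq:nonzero}
E_0\neq0\ \text{ and }\ \Ext^{-1}(E_0,E_0)=0\ \Longrightarrow\ E_K\neq0.
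\end{equation}

Since $Y\subset\fY$ is a divisor with trivial normal bundle, every
$B\in\Db(Y)$ sits in an exact triangle
\begin{equation}\label{eq:divisor}
B[1]\to\iota^*\iota_*B\to B.
\end{equation}
The objects $\iota_*B$ generate the category of torsion complexes. So
$[E_K]\mapsto[E_0]$ defines a homomorphism
$\spe:\KG(\Db(\fY_K))\to\KG(Y)$, which preserves the Euler form.

We will also use \cite[Tag 09AW]{St}: if $S$ is a $t$-adically
complete ring and $M_m\in\D(S/t^{m+1})$ is a compatible system with
$M_0$ perfect, then $R\lim M_m$ is a perfect complex over $S$ with
reductions $M_m$. When $t$ is a non-zero-divisor, it follows that a
derived $t$-complete complex with perfect reduction is perfect.
Applied on affine open sets, the statement also shows that a compatible
system of perfect complexes on the $\fY_m$ comes from an object of
$\Db(\fY)$, namely from its homotopy limit.

\subsection{Semistable reduction}
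Let $\sigma=(Z,\kp)$ be a stability condition on $\Db(Y)$ with respect
to $v$. Define $\kp_K(\phi)\subset\Db(\fY_K)$ as the full subcategory
of objects that have a model $E$ with $E_0\in\kp(\phi)$.

\begin{prop}\label{prop:deform}
The pair $\sigma_K:=(Z\circ\spe,\kp_K)$ is a stability condition on
$\Db(\fY_K)$ with respect to $v\circ\spe$. For $E\in\Db(\fY)$ with
$E_K\neq0$ one has
\begin{equation}\label{eq:phases}
\phi^-(E_0)\leq\phi^-(E_K)\leq\phi^+(E_K)\leq\phi^+(E_0).
\end{equation}
The map $\sigma\mapsto\sigma_K$ is continuous.
\end{prop}

The essential point is to lift the first Harder--Narasimhan factor of
a suitable reduction.

\begin{lem}\label{lem:Langton}
Let $E\in\Db(\fY)$ with $E_K\neq0$. Then there is an exact triangle
$F\to E'\to G$ in $\Db(\fY)$ such that $E'_K\cong E_K$,
$$m(E'_0)\leq m(E_0),\qquad\phi^+(E'_0)\leq\phi^+(E_0),$$
and $F_0\to E'_0$ is the first step of the Harder--Narasimhan
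filtration of $E'_0$.
\end{lem}

\begin{proof}
Consider all models $E'$ of $E_K$ with $m(E'_0)\leq m(E_0)$. To each
of them attach the pair $(\phi^+(E'_0),|Z(A')|)$, where $A'$ is the
first Harder--Narasimhan factor of $E'_0\neq0$. By the support
property, $Z(A')$ takes only finitely many values. By
\eqref{eq:homvan}, we have $\phi^+(E'_0)\geq\phi^-(E_0)$. Hence there
is a model $E^0$ for which the pair is minimal in the lexicographic
order. Put $\phi:=\phi^+(E^0_0)$, so that $\phi\leq\phi^+(E_0)$.

We construct a tower $\ldots\to E^2\to E^1\to E^0$ of such minimal
models. Given $E^k$, let $A^k\to E^k_0\to B^k$ be the exact triangle
with $A^k\in\kp(\phi)$ and $B^k\in\kp(<\phi)$. Define $E^{k+1}$ by the
exact triangle
$$E^{k+1}\to E^k\to\iota_*B^k,$$
in which the second map is adjoint to $E^k_0\to B^k$. It is again a
model of $E_K$. Apply the octahedral axiom to
$E_0^k\to\iota^*\iota_*B^k\to B^k$ and use \eqref{eq:divisor}. This
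gives an exact triangle
\begin{equation}\label{eq:flip}
B^k\to E^{k+1}_0\to A^k
\end{equation}
such that $E_0^{k+1}\to E_0^k$ is the composition
$E_0^{k+1}\to A^k\to E_0^k$. In particular,
$m(E_0^{k+1})\leq m(A^k)+m(B^k)=m(E_0^k)$ and
$\phi^+(E_0^{k+1})\leq\phi$. By minimality, $\phi^+(E_0^{k+1})=\phi$
and $|Z(A^{k+1})|\geq|Z(A^k)|$.

For every $S\in\kp(\phi)$ we have $\Hom(S,B^k)=0$. So by
\eqref{eq:flip} the map
$$\Hom(S,A^{k+1})\cong\Hom(S,E_0^{k+1})\to\Hom(S,A^k)$$
is injective, i.e.\ $A^{k+1}\to A^k$ is a monomorphism in the abelian
category $\kp(\phi)$. Comparing central charges, we see that it is an
isomorphism. Thus $E^{k+1}$ is minimal and the construction continues.

Let $F$ be the homotopy limit of the $E^k$ in the derived category of
all $\ko_\fY$-modules. As $\iota_*\ko_Y$ is perfect, the functor
$\iota_*\iota^*=(-)\otimes\iota_*\ko_Y$ commutes with homotopy limits.
The tower $(E^k_0)$ is interleaved with the tower $(A^k)$, whose
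transition maps are isomorphisms. Therefore the composition
$\iota^*F\to E^1_0\to A^0$ becomes an isomorphism after applying
$\iota_*$, and so it is an isomorphism.

It remains to check that $F\in\Db(\fY)$. It is derived $t$-complete,
because the $E^k$ are. For an affine open set $U=\Spf(S)$, the complex
$M:=R\Gamma(U,F)$ is derived complete with perfect reduction
$R\Gamma(U,A^0)$. Hence $M$ is perfect. The natural map
$M\otimes_S\ko_U\to F|_U$ is a map of derived complete objects and an
isomorphism modulo $t$. It is thus an isomorphism. Now take
$E':=E^0$ and let $G$ be the cone of $F\to E^0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:deform}]
By \eqref{eq:homvan} there are no non-trivial morphisms from
$\kp_K(\phi)$ to $\kp_K(\phi')$ for $\phi>\phi'$. The compatibility
with the shift and the central charge, and the support property, are
clear from the definition.

We claim that every $E_K\neq0$ has a Harder--Narasimhan filtration
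with phases at most $\phi^+(E_0)$. Take the triangle of Lemma
\ref{lem:Langton}. Then $F_K\in\kp_K(\phi)$ with
$\phi\leq\phi^+(E_0)$. If $G_K=0$, we are done. Otherwise
$\phi^+(G_0)<\phi$ and $m(G_0)\leq m(E_0)-|Z(F_0)|$, and we repeat the
argument with $G$. The support property bounds $|Z(F_0)|$ from below
by a fixed positive number, so the process stops.

This also proves the last inequality in \eqref{eq:phases}. For the
first one, apply \eqref{eq:homvan} to the non-zero map from $E_K$ to
its last Harder--Narasimhan factor. Finally, if
$\kp(\phi)\subset\kp'([\phi-\varepsilon,\phi+\varepsilon])$ for all
$\phi$, then by \eqref{eq:phases} the same holds for $\kp_K$ and
$\kp'_K$. So the distance between slicings does not increase
\cite[Lemma 6.1]{Br}, which gives the continuity.
\end{proof}

\begin{remark}\label{rem:algebraic}
Suppose that $\fY$ is the completion of a smooth projective scheme
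$\ky\to\Spec(R)$. By Grothendieck's existence theorem, $\Db(\fY_K)$ is
then the derived category of the usual generic fibre $\ky_K$. A base
change to $\CC[[t^{1/m}]]$ does not change the reduction of a model,
so it preserves semistability. Every object and every morphism over
$\overline K=\bigcup_m\CC((t^{1/m}))$ is defined over a finite
extension of $K$. Hence we obtain a stability condition
$\sigma_{\overline K}$ on $\Db(\ky_{\overline K})$, whose semistable
objects are those having a model with semistable reduction over some
$\CC[[t^{1/m}]]$. The inequalities \eqref{eq:phases} and the
continuity in $\sigma$ remain valid.
\end{remark}

\subsection{Large volume families}
The following definition collects the properties of Li's stability
conditions that we need. Its last condition reflects the polynomial
stability conditions which describe the large volume limit in Bayer's
work \cite{Ba}.

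\begin{definition}\label{def:LV}
Let $Y$ be a smooth projective variety over an algebraically closed
field. Fix $a_0\geq1$, $C>0$ and an even power series
$\theta\in\RR[[x]]$ with $\theta(0)=1$. A \emph{large volume family of
type} $(a_0,C,\theta)$ on $Y$ consists of a homomorphism
$F\mapsto p_F$ from $\KG(Y)$ onto a finitely generated group of
rational polynomials of degree at most $\dim Y$, and a continuous
family $\sigma^a=(Z^a,\kp^a)$, $a\in[a_0,\infty)$, of stability
conditions with respect to it, such that:

i) $Z^a(F)=-\big(\theta(d/dx)\,p_F\big)(-ia)$ for all $F$.

ii) $\|p_F\|_a\leq C|Z^a(F)|$ if $a$ is rational and $F$ is
$\sigma^a$-semistable.

iii) $|\chi(F,F')|\leq C|Z^{a_0}(F)|\,|Z^{a_0}(F')|$ if $F$ and $F'$
are $\sigma^{a_0}$-semistable.

iv) For every coherent sheaf $F\neq0$ with support of dimension $e$,
$$\liminf_{a\to\infty}\phi^-_a(F)\geq1-\frac e2\quad\text{and}\quad
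\limsup_{a\to\infty}\phi^+_a(\DD F)\leq1+\frac e2.$$
\end{definition}

By \eqref{eq:perv}, a perverse object $E\neq0$ is an iterated
extension of objects $F[i]$, with $F$ a sheaf of dimension at most
$2i$. It is also an iterated extension of objects $(\DD F)[-i]$, with
$F$ of the same kind. So iv) implies
\begin{equation}\label{eq:limit}
\lim_{a\to\infty}\phi_a^\pm(E)=1\quad\text{for all }0\neq E\in\Per(Y).
\end{equation}

Let us recall the construction of \cite{Li,LLL}. Let $A$ be the $r$-th
power of a complex elliptic curve and $H$ the sum of the pull-backs of
a point from the factors. Let
$g:A\to(\PP^1)^r\to{\rm Sym}^r\PP^1=\PP^r$ be the quotient by the sign
changes and the permutations. Fix a smooth subvariety
$j:Y\hookrightarrow\PP^r$. We use the following results.

\smallskip

(a) There is a continuous family of numerical stability conditions
$\tau^{\alpha,\beta}$ on $A$, $(\alpha,\beta)\in\RR_{>0}\times\RR$,
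with central charge
$W^{\alpha,\beta}=-\int_Ae^{-(\beta+i\alpha)H}\ch$ and with skyscraper
sheaves of phase one. The numbers $H^k\ch_{r-k}$ factor through the
lattice for which they have the support property. For rational
$\alpha,\beta$, an object $G$ is $\tau^{m^2\alpha,m^2\beta}$-semistable
if and only if $[m]_*G$ is $\tau^{\alpha,\beta}$-semistable, where
$[m]$ is multiplication by $m$. See \cite{Liu}, \cite[Sect.\ 5]{Li}
and, for real parameters, \cite{LLL}.

(b) Declaring $G\in\Db(\PP^r)$ to be semistable of phase $\phi$ if
$g^*G$ is so for $\tau^{\alpha,\beta}$ defines a stability condition
on $\PP^r$. For $\alpha\gg0$, the functor $g^*j_*$ defines one on $Y$
in the same way \cite{Li,LLL}.

(c) These are stability conditions over $\CC$ in the sense of
\cite{BLMNPS}, see \cite[Thm.\ 1.1]{LLL}. In particular, $\phi^+$ is
upper and $\phi^-$ is lower semicontinuous in families of complexes
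\cite[Lemma 20.4]{BLMNPS}. They also satisfy a mass-Hom bound: for
every $G$ there is a constant $C_G$ with
$\dim\Hom(G,F)\leq C_G\,m(F)$ for all $F$ \cite[Thm.\ 1.3]{LLL}.

(d) A connected algebraic group of automorphisms preserves every
numerical stability condition \cite[Thm.\ 3.5.1]{Po}. On an abelian
variety, skyscraper sheaves are stable for every numerical stability
condition \cite[Thm.\ 1.1]{FLZ}.

\begin{prop}\label{prop:LV}
Every smooth complex projective variety $Y\subset\PP^r$ has a large
volume family for which $p_F$ is the Hilbert polynomial of $F$.
\end{prop}

\begin{proof}
Put $\beta:=-(r+1)$ and choose $a_0\gg0$. For $a\geq a_0$ let
$\sigma^a$ be the stability condition on $Y$, or on $\PP^r$, induced by
$\tau^{2a,\beta}$ as in (b), with the central charge divided by
$\deg g$. The functors $j_*$ and $g^*$ preserve Harder--Narasimhan
filtrations, so the family is continuous.

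i) Let $h$ be the hyperplane class. Then $g^*h=2H$ and
$$e^{(r+1)h/2}=\theta(h)\,\td(\PP^r)\quad\text{for}\quad
\theta(x):=\Big(\frac{\sinh(x/2)}{x/2}\Big)^{r+1}.$$
Thus $Z^a(F)=-\int_{\PP^r}e^{-iah}\,\theta(h)\,\ch(j_*F)\,\td(\PP^r)$.
By Riemann--Roch this is the required formula.

ii) Write $2a=m^2\alpha$ with $m\in\ZZ_{>0}$ and $\alpha\in[1,4]$. The
pair $(\alpha,\beta/m^2)$ lies in a fixed compact set, on which the
constant in the support property can be chosen uniformly. Let $F$ be
$\sigma^a$-semistable and $G:=g^*j_*F$. The push-forward $[m]_*$
multiplies $H^k\ch_{r-k}$ by $m^{2k}$. So the support property for
$[m]_*G$ gives
$$m^{2k}\,|H^k\ch_{r-k}(G)|\leq C'|W^{\alpha,\beta/m^2}([m]_*G)|
=C'|W^{2a,\beta}(G)|,$$
with $C'$ independent of $a$ and $F$. The coefficient of $x^l$ in
$p_F$ is a fixed linear combination of the $H^k\ch_{r-k}(G)$ with
$k\geq l$. As $1\leq a\leq2m^2$, the assertion follows.

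iii) Fix $G\in\Db(Y)$ and let $F$ be $\sigma^{a_0}$-semistable of
phase $\phi$. By Serre duality, $\Hom(G,F[k])\neq0$ forces
$\phi^-(G)\leq\phi+k\leq\phi^+(G\otimes\omega_Y[\dim Y])$. So only a
bounded number of $k$ contribute to $\chi(G,F)$, and (c) yields
$|\chi(G,F)|\leq C'_G|Z^{a_0}(F)|$. Let $G$ run through a basis of
$\Knum(Y)$. We find that the norm of $[F]\in\Knum(Y)$ is bounded by a
multiple of $|Z^{a_0}(F)|$, which implies iii).

iv) Since $j_*$ commutes with $\DD$, we may work on $\PP^r$. We first
show that
\begin{equation}\label{eq:linear}
\lim_{a\to\infty}\phi_a^\pm(\ko_L(k))=1-\frac e2
\end{equation}
for every linear subspace $L$ of dimension $e$ and every $k$.

Consider on $A$ a sheaf $G=G_1\boxtimes\ldots\boxtimes G_r$, where $e$
of the factors are line bundles and the others are skyscraper sheaves.
It is the image of a skyscraper sheaf under an autoequivalence, and
hence stable by (d). Suppose that $G_l$ is a line bundle, and let $G'$
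be obtained by replacing it by a skyscraper sheaf. Then
$$W^{2a,\beta}(G)=(\deg G_l-\beta-2ia)\,W^{2a,\beta}(G').$$
The first factor has argument $-\pi\vartheta$, where
$\vartheta\in(0,1)$ tends to $1/2$ as $a\to\infty$. Both $\Hom(G,G')$
and $\Hom(G',G[1])$ are non-zero, so
$\phi(G')-1\leq\phi(G)\leq\phi(G')$. Therefore
$\phi(G)=\phi(G')-\vartheta$. By induction on $e$, the phase of $G$
tends to $1-e/2$.

By (d) we may move $L$ by ${\rm PGL}_{r+1}$. Choose it to be the space
of divisors in ${\rm Sym}^r\PP^1$ that contain $r-e$ given general
points of $\PP^1$. Then $g^*\ko_L$ is the tensor product of $r-e$
sheaves $\ko_D$. Each $D$ is a sum of fibres of the projections of $A$
to its factors, and no fibre occurs twice. So $g^*\ko_L(k)$ is an
iterated extension of sheaves $G$ as above. This proves
\eqref{eq:linear}.

Now let $F$ be a sheaf of dimension $e$. Choose a linear subspace $L'$
of dimension $r-e-1$ disjoint from its support, and a complementary
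subspace $L$. There is a $\CC^*$-action which contracts
$\PP^r\setminus L'$ onto $L$. A flat limit $F'$ of the translates of
$F$ is set-theoretically supported on $L$. By (c) and (d),
$$\phi_a^-(F)\geq\phi^-_a(F')\quad\text{and}\quad
\phi_a^+(\DD F)\leq\phi^+_a(\DD F').$$
The sheaf $F'$ is filtered by $\ko_L$-modules, and these have finite
resolutions by sums of line bundles. Hence $F'$ is an iterated
extension of objects $\ko_L(k)[l]$ with $l\geq0$, and $\DD F'$ is an
iterated extension of objects $\ko_L(k')[e-l]$ with $l\geq0$. Now iv)
follows from \eqref{eq:linear}.
\end{proof}

\begin{lem}\label{lem:LVgeneric}
Let $\ky\to\Spec(R)$ be smooth and projective, and let $(p,\sigma^a)$
be a large volume family on its special fibre. Then
$(p\circ\spe,\sigma^a_{\overline K})$ is a large volume family of the
same type on $\ky_{\overline K}$.
\end{lem}

\begin{proof}
Continuity holds by Remark \ref{rem:algebraic}. Conditions i)--iii)
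are inherited, since semistable objects have semistable reductions and
$\spe$ preserves $\chi$. After a finite base change, a sheaf of
dimension $e$ on $\ky_{\overline K}$ has a model $F$ which is a flat
sheaf. Then $F_0$ is a sheaf of dimension $e$, and the relative dual of
$F$ has reduction $\DD F_0$. So iv) follows from \eqref{eq:phases}.
\end{proof}

\section{Perverse sheaves on hyperk\"ahler manifolds}\label{sect:HK}

In this section we prove Theorem \ref{thm:main}, in a slightly more
general setting. The base point is assumed to be very general only in
Section \ref{subsec:end}. We refer to \cite{Be,Hu} for the local
Torelli theorem and for the Fujiki relation
$\int\alpha^{2n}=c\,q(\alpha)^n$.

Fix a hyperk\"ahler manifold $X$ of dimension $2n$ and a sublattice
$N$ of its N\'eron--Severi group, possibly zero, such that
\begin{equation}\label{eq:hyp}
N\text{ is orthogonal to a K\"ahler class}\quad\text{and}\quad
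b_2(X)-\rk\, N\geq5.
\end{equation}
Then $T:=N^\perp\subset H^2(X,\QQ)$ has signature $(3,\dim T-3)$. Let
$\pi:\kx\to B$ be the restriction of the Kuranishi family to the locus
where $N$ stays of type $(1,1)$. We take $B$ to be a small ball, so
that the cohomology rings of the fibres $X_b$ are identified and each
$X_b$ has a K\"ahler class in $T_\RR$. The period map identifies $B$
with an open set of oriented positive planes $\Pi_b\subset T_\RR$.

\begin{definition}
An object $E\in\Db(X_b)$ \emph{extends} if it is the restriction of an
object $\ke\in\Db(\pi^{-1}(U))$ for some open neighbourhood $U$ of $b$.
It is \emph{even} if there is a polynomial $P_E\in\QQ[x]$ with
\begin{equation}\label{eq:even}
\int_{X_b}e^\alpha\,\ch(E)\,\td(X_b)=P_E(q(\alpha))
\quad\text{for all }\alpha\in T.
\end{equation}
\end{definition}

Note that \eqref{eq:even} is an identity of polynomials on $T$. It
therefore remains true after any extension of scalars.

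\subsection{Projective fibres with uniform constants}
The next proposition is the only place where $\dim T\geq5$ is used.

\begin{prop}\label{prop:uniform}
For every $b\in B$ there are a type $(a_0,C,\theta)$ and a number
$d>0$ with the following property. Every neighbourhood of $b$ contains
a point $u$ such that $X_u$ is projective and has a large volume
family of type $(a_0,C,\theta)$ with
\begin{equation}\label{eq:pP}
p_F(x)=P_F(dx^2)\quad\text{for all even }F\in\Db(X_u).
\end{equation}
\end{prop}

\begin{proof}
We proceed in three steps.

\smallskip

\noindent i) Choice of a fixed projective fibre. Let $\omega\in T_\RR$
be a K\"ahler class on $X_b$. Being K\"ahler is an open condition. So
there are neighbourhoods $B'$ of $b$ and $O\subset H^2(X,\RR)$ of
$\omega$ such that a class in $O$ is K\"ahler on every fibre over $B'$
on which it has type $(1,1)$. For $\eta\in O\cap T_\RR$ put
$B_\eta:=\{u\in B'\mid\eta\perp\Pi_u\}$. The equation of $B_\omega$
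has non-zero differential at $b$. After shrinking $B'$ and $O$, we can
thus assume that $B'$ is the product of a ball $W$ and a disc, and
that each $B_\eta$ is the graph of a holomorphic function $f_\eta$ on
$W$ which depends continuously on $\eta$.

The space $\omega^\perp\subset T_\RR$ has dimension at least four.
Hence it contains a plane $\Pi'$, with period point in $B'$, such that
$\Pi'\cap\Pi_b=0$. Choose $o\in B'$ such that $\Pi_o$ is defined over
$\QQ$ and very close to $\Pi'$. Then $(\Pi_o+\Pi_b)^\perp\subset T_\RR$
is close to $(\Pi'+\Pi_b)^\perp$, which contains $\omega$. So there is
a class $\omega'\in O\cap T_\RR$ orthogonal to both $\Pi_o$ and
$\Pi_b$. As $\Pi_o^\perp$ is rational, $\omega'$ is a limit of classes
$\eta\in O\cap T\cap\Pi_o^\perp$.

In particular, $X_o$ has a very ample class $h\in T$. We fix it and
put $d:=q(h)$. Let $(a_0,C,\theta)$ be the type of the large volume
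family on $(X_o,h)$ given by Proposition \ref{prop:LV}.

\smallskip

\noindent ii) Choice of $u$. Let $U$ be an open neighbourhood of $b$.
Choose a relatively compact disc $\Delta\subset W$ that contains the
projections of $o$ and $b$. For $\eta\in O\cap T\cap\Pi_o^\perp$, the
graph $\Delta_\eta$ of $f_\eta|_\Delta$ passes through $o$. If $\eta$
is close enough to $\omega'$, then $\Delta_\eta$ meets $U$. Fix such
an $\eta$.

The rational classes in $O\cap(\QQ\eta+N_\QQ)$ span $\QQ\eta+N_\QQ$
and are ample on all fibres over $B_\eta$. Choose a basis among them.
Suitable multiples of its elements embed the family over $\Delta_\eta$
into a product of projective spaces. We obtain a holomorphic map from
$\Delta_\eta$ to the Hilbert scheme of this product. The Zariski
closure $V$ of its image is irreducible, and it is defined over a
countable algebraically closed subfield $k\subset\CC$.

A proper closed subset of $V$ has countable preimage in $\Delta_\eta$.
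So we can choose $u\in\Delta_\eta\cap U$ whose image lies in no proper
closed subset defined over $k$. It gives an embedding
$k(V)\hookrightarrow\CC$. On the other hand, the Taylor expansion at
$o$ defines a dominant morphism $\Spec(R)\to V$. It gives an embedding
$k(V)\hookrightarrow\overline K$ and a smooth projective scheme
$\ky\to\Spec(R)$ with special fibre $X_o$. Both $\CC$ and
$\overline K$ are algebraically closed of transcendence degree
$2^{\aleph_0}$ over $k(V)$. Hence they are isomorphic over $k(V)$, and
such an isomorphism identifies the schemes $X_u$ and
$\ky_{\overline K}$. By Lemma \ref{lem:LVgeneric}, $X_u$ has a large
volume family of type $(a_0,C,\theta)$. Here $p_F$ is the Hilbert
polynomial of $\spe(F)$ with respect to $h$.

\smallskip

\noindent iii) Proof of \eqref{eq:pP}. Smooth and proper base change
yields an isomorphism of rings
$$\psi:\bigoplus_iH^{2i}(X_u,\QQ_\ell(i))\longrightarrow
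\bigoplus_iH^{2i}(X_o,\QQ_\ell(i)).$$
It is compatible with the integrals and the Todd classes, and
$\psi(\ch(F))=\ch(\spe(F))$. It fixes $\eta$ and $N$, because these
classes come from the ambient product of projective spaces. The Fujiki
relation gives $(q\circ\psi)^n=q^n$, so $q\circ\psi$ is a constant
multiple of $q$. Evaluation at $\eta$ shows that $\psi$ is an
isometry. Thus $h':=\psi^{-1}(h)$ lies in $T\otimes\QQ_\ell$ and
$q(h')=d$. For even $F$ we conclude that
$$p_F(x)=\int_{X_o}e^{xh}\,\ch(\spe(F))\,\td(X_o)
=\int_{X_u}e^{xh'}\,\ch(F)\,\td(X_u)=P_F(dx^2).\qedhere$$
\end{proof}

\subsection{A non-algebraic direction}
We now deform a projective fibre in such a way that only even objects
survive.

\begin{lem}\label{lem:direction}
Suppose that $X_u$ is projective. Then there is a formal deformation
$\fX\to\Spf(R)$ of $X_u$ with the following properties.

{\rm i)} The reduction of every object of $\Db(\fX)$ is even.

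{\rm ii)} Every object of $\Db(X_u)$ that extends is the reduction of
an object of $\Db(\fX)$.
\end{lem}

\begin{proof}
A tangent vector $\kappa\in T_uB\subset H^1(X_u,T_{X_u})$ acts by
contraction on $H^*(X_u,\CC)$, as a derivation $D_\kappa$ of bidegree
$(-1,1)$. For a rational cohomology class $\gamma$, the condition
$D_\kappa\gamma=0$ defines a linear subspace of $T_uB$. There are only
countably many of these. So we can choose $\kappa_0$ such that every
rational class killed by $D_{\kappa_0}$ is killed by all $D_\kappa$.

Take a holomorphic arc in $B$ through $u$ with tangent vector
$\kappa_0$. By GAGA, the infinitesimal deformations of $X_u$ as a
complex manifold and as a scheme are the same. The arc thus defines a
formal deformation $\fX$. An object that extends restricts to a
compatible system of perfect complexes on the $\fX_m$, which are
algebraic by GAGA for proper schemes. So ii) follows from the end of
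Section \ref{subsec:models}.

Let $F\in\Db(\fX)$. Since $F_0$ deforms to first order, the product of
its Atiyah class with $\kappa_0$ vanishes \cite{HT}. Composing with
powers of the Atiyah class and taking traces gives
$D_{\kappa_0}\ch(F_0)=0$, see \cite{BF}. The same applies to the
tangent bundle. Hence $\gamma:=\ch(F_0)\,\td(X_u)$ is killed by all
$D_\kappa$, $\kappa\in T_uB$. As $D_\kappa$ vanishes on $H^{4n}$, the
polynomial $f(\alpha):=\int e^\alpha\gamma$ is annihilated by the
endomorphism $D_\kappa$ of $H^2(X_u,\CC)$.

The same argument for $\gamma=1$, together with the Fujiki relation,
shows that $D_\kappa$ lies in $\mathfrak{so}(H^2)=\bigwedge^2H^2$. Let
$\zeta$ be the class of the symplectic form. For reasons of bidegree,
$D_\kappa=\overline\zeta\wedge\xi$ with $\xi\in H^{1,1}(X_u)$. By the
local Torelli theorem, $\xi$ runs through the orthogonal complement
$\Pi_u^\perp$ of $\Pi_u$ in $T_\CC$. Since $f$ is real, it is also
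annihilated by the conjugate endomorphisms. So it is annihilated by
$(\Pi_u\otimes\CC)\wedge\Pi_u^\perp$, and this subspace generates the
Lie algebra $\mathfrak{so}(T_\CC)$. Therefore $f|_T$ is a polynomial
in $q$, which proves i).
\end{proof}

\subsection{The main inequality}
Combining the two deformations gives the result announced in (B).

\begin{thm}\label{thm:ineq}
Assume \eqref{eq:hyp} and let $b\in B$ be arbitrary. Then every object
of $\Db(X_b)$ that extends is even. Moreover, there are constants
$s_0,C_0>0$ such that all non-zero perverse objects $E,E'$ that extend
satisfy
\begin{align}
0<\|P_E\|_s&\leq C_0\,P_E(-s)\quad\text{for all }s\geq s_0,
\label{eq:BG}\\
|\chi(E,E')|&\leq C_0\,\|P_E\|_{s_0}\|P_{E'}\|_{s_0}.\label{eq:chi}
\end{align}
\end{thm}

\begin{proof}
Fix $(a_0,C,\theta)$ and $d$ as in Proposition \ref{prop:uniform}. Let
$\ke$ be an extension of an object $E$ over a connected neighbourhood
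$U$ of $b$. Choose $u\in U$ and the family $\sigma^a$ on $X_u$ as in
that proposition, and $\fX$ as in Lemma \ref{lem:direction}. The
restriction $E_u$ of $\ke$ to $X_u$ is the reduction of some
$F\in\Db(\fX)$, and so it is even. As $\ch(E)=\ch(E_u)$, the object
$E$ is even and $P_E=P_{E_u}$.

Now let $E$ be perverse and non-zero. By Lemma \ref{lem:open} we may
assume, after shrinking $U$ before choosing $u$, that $E_u$ is perverse
and non-zero as well. Then $\Ext^{-1}(E_u,E_u)=0$ by Lemma
\ref{lem:negative}, and hence $F_K\neq0$ by \eqref{eq:nonzero}.

Consider the continuous family $\sigma^a_K$ on $\Db(\fX_K)$. For every
$G\in\Db(\fX)$ the polynomial $p_{G_0}$ is even, by Lemma
\ref{lem:direction} and \eqref{eq:pP}. Since $\theta$ is even too,
$Z^a(G_0)$ is real. Thus all $\sigma^a_K$-semistable objects have
integral phases. The functions $a\mapsto\phi^\pm_a(F_K)$ are
continuous, so they are constant. By \eqref{eq:phases} they lie between
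$\phi_a^-(E_u)$ and $\phi_a^+(E_u)$, which both tend to $1$ by
\eqref{eq:limit}. We conclude that
$$F_K\in\kp^a_K(1)\quad\text{for all }a\geq a_0.$$
By the definition of $\kp_K^a$, the class $[E_u]=\spe[F_K]\in\KG(X_u)$
is therefore represented by a non-zero object of $\kp^a(1)$, for each
$a\geq a_0$.

Let $a\geq a_0$ be rational. Put $s:=da^2$ and $p:=p_{E_u}$. By
\eqref{eq:pP} we have $\|p\|_a=\|P_E\|_s$ and $p(-ia)=P_E(-s)$. The
number $-Z^a(E_u)$ is positive, so $P_E\neq0$, and Definition
\ref{def:LV} ii) gives
$$\|P_E\|_s\leq-C\,Z^a(E_u).$$
By Definition \ref{def:LV} i), $Z^a(E_u)+p(-ia)$ is a fixed linear
combination of the derivatives $p^{(k)}(-ia)$ with $2\leq k\leq2n$.
Hence
\begin{equation}\label{eq:error}
|Z^a(E_u)+P_E(-s)|\leq c\,a^{-2}\|P_E\|_s
\end{equation}
for all real $a\geq a_0$, with $c$ depending only on $\theta$ and $n$.
For rational $a$ with $a^2\geq2cC$ we obtain
$\|P_E\|_s\leq2C\,P_E(-s)$. By continuity this proves \eqref{eq:BG}
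with $s_0:=d\max(a_0^2,2cC)$.

For \eqref{eq:chi}, choose the same $u$ for $E$ and $E'$. Then
$\chi(E,E')=\chi(E_u,E'_u)$, and both $[E_u]$ and $[E'_u]$ are classes
of $\sigma^{a_0}$-semistable objects. By \eqref{eq:error} we have
$|Z^{a_0}(E_u)|\leq(1+c)\|P_E\|_{s_0}$, and similarly for $E'$. So
Definition \ref{def:LV} iii) gives the claim. None of the constants
depends on $E$, $E'$ or $u$.
\end{proof}

In particular, if a non-zero vector bundle $F$ on $X_b$ extends, then
$$(-1)^n\int_{X_b}e^{-i\omega}\,\ch(F)\,\td(X_b)>0$$
for all $\omega\in T_\RR$ with $q(\omega)\geq s_0$. No stability of
$F$ is required.

\subsection{The very general fibre}\label{subsec:end}
Theorem \ref{thm:main} is the case $N=0$ of the following result.

\begin{thm}\label{thm:lattice}
Assume \eqref{eq:hyp} and let $b\in B$ be very general. Then every
object of $\Db(X_b)$ is even, and the image $\Lambda$ of
$$v:\KG(X_b)\to\Knum(X_b)\oplus\QQ[x],\qquad E\mapsto([E],P_E),$$
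is a lattice of finite rank. The category $\Per(X_b)$ is of finite
length and is the heart of a bounded $t$-structure. For every K\"ahler
class $\omega\in T_\RR$ with $q(\omega)\geq s_0$, the pair
$(Z_\omega,\Per(X_b))$ is a stability condition with respect to $v$,
and all skyscraper sheaves are stable.
\end{thm}

\begin{proof}
By Proposition \ref{prop:extend}, every object of $\Db(X_b)$ extends.
So every object is even by Theorem \ref{thm:ineq}. The Euler form can
be computed by Riemann--Roch on a nearby projective fibre. Hence $v$
factors through the group of Chern characters, which is finitely
generated, and $\Lambda$ is a lattice of finite rank.

Let $S\subset X_b$ be an irreducible analytic subset and
$\omega\in T_\RR$ a K\"ahler class. Since
$\int_S\omega^{\dim S}>0$, the polynomial
$$\int e^{x\omega}\,\ch(\ko_S)\,\td(X_b)=P_{\ko_S}(q(\omega)x^2)$$
has degree $\dim S$. Thus $\dim S$ is even. By Proposition
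\ref{prop:tstr}, $\Per(X_b)$ is the heart of a bounded $t$-structure,
and the skyscraper sheaves are simple objects in it.

Suppose that $s:=q(\omega)\geq s_0$. By \eqref{eq:even} we have
$Z_\omega(E)=-P_E(-s)$, and by \eqref{eq:BG} this is a negative real
number for all $0\neq E\in\Per(X_b)$. Put $\kp(k):=\Per(X_b)[k-1]$ for
$k\in\ZZ$ and $\kp(\phi):=0$ for $\phi\notin\ZZ$. This is a slicing
compatible with $Z_\omega$, whose Harder--Narasimhan filtrations are
given by the truncations of the $t$-structure.

Choose perverse objects $E'_1,\ldots,E'_m$ that generate $\Knum(X_b)$.
Then $\|P_E\|_{s_0}+\sum_k|\chi(E'_k,E)|$ defines a norm on
$\Lambda_\RR$. By \eqref{eq:BG} and \eqref{eq:chi}, on $\Per(X_b)$ it
is bounded by a constant multiple of $|Z_\omega(E)|$. This is the
support property. It implies that the additive function $-Z_\omega$ is
bounded from below by a positive constant on non-zero perverse objects.
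So $\Per(X_b)$ has finite length. Finally, simple objects of the heart
are stable.
\end{proof}

\begin{remark}\label{rem:nondeg}
i) For every homomorphism $\rho:\Lambda\to\RR$, the central charge
$\rho-iZ_\omega$ maps the non-zero perverse objects to the open upper
half plane. It has Harder--Narasimhan filtrations because the heart has
finite length, and it has the support property because
$|\rho-iZ_\omega|\geq|Z_\omega|$. This gives stability conditions with
non-real central charge.

ii) For a very general K3 surface, the heart is generated by the
sheaves $\ko_x$ and the shifts $F[1]$ of vector bundles. Here
$P_{F[1]}(-s)=s\cdot\rk(F)/2-\chi(F)$, and \eqref{eq:BG} amounts to an
upper bound for $\chi(F)/\rk(F)$. This is the situation studied in
\cite{HMS1}.
\end{remark}

\appendix

\section{Complexes on compact complex manifolds}

The results of this appendix do not involve hyperk\"ahler geometry or
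stability conditions. The first part adapts the construction of
perverse coherent sheaves due to Deligne, Arinkin--Bezrukavnikov
\cite{AB} and Kashiwara \cite{Ka}. The second part is a countability
argument of a familiar kind. Proofs are included since we need the
statements in the analytic category.

\subsection{Perverse coherent sheaves}
Let $Y$ be a compact complex manifold. Denote by
$\pD^{\leq0}\subset\Db(Y)$ the subcategory defined by the first
condition in \eqref{eq:perv}, and put
$\pD^{\geq0}:=\DD(\pD^{\leq0})$ and $\pD^{\geq1}:=\pD^{\geq0}[-1]$.
These subcategories are closed under extensions. Recall that for a
coherent sheaf $F$ of dimension at most $e$, the complex $\DD F$ lies
in degrees $[-e,0]$ and $\dim\Supp\,\kh^{-k}(\DD F)\leq k$ for all $k$.

\begin{lem}\label{lem:negative}
For $E\in\pD^{\leq0}$ and $E'\in\pD^{\geq0}$, the complex
$\RHom(E,E')$ has no cohomology sheaves in negative degrees.
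\end{lem}

\begin{proof}
We may assume that $E=F[k]$ and $\DD E'=G[l]$, where $F$ and $G$ are
sheaves of dimension at most $2k$ and $2l$. The cohomology sheaves of
$E\otimes\DD E'$ lie in degrees at most $-(k+l)$. Their dimension is at
most $2\min(k,l)\leq k+l$. Hence $\RHom(E,E')=\DD(E\otimes\DD E')$
lies in non-negative degrees.
\end{proof}

\begin{prop}\label{prop:tstr}
Suppose that all irreducible analytic subsets of $Y$ have even
dimension. Then $(\pD^{\leq0},\pD^{\geq0})$ is a bounded
$t$-structure, and the skyscraper sheaves are simple objects of its
heart $\Per(Y)$.
\end{prop}

\begin{proof}
Boundedness and the inclusion $\pD^{\leq0}[1]\subset\pD^{\leq0}$ are
clear, and $\Hom(\pD^{\leq0},\pD^{\geq1})=0$ by Lemma
\ref{lem:negative}. It remains to show that every $E$ sits in an exact
triangle $E'\to E\to E''$ with $E'\in\pD^{\leq0}$ and
$E''\in\pD^{\geq1}$. We use induction on the dimension $2e$ of the
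support of $E$.

The standard truncation gives a triangle $E_1\to E\to E_2$ with
$E_1:=\tau_{\leq-e}E\in\pD^{\leq0}$ and $E_2:=\tau_{>-e}E$. Outside an
analytic set of dimension less than $2e$, the complex $\DD E_2$ lies in
degrees at most $-e-1$. Dualizing its truncation triangle gives an
exact triangle
$$E_3:=\DD(\tau_{\geq-e}\DD E_2)\to E_2\to
E_4:=\DD(\tau_{\leq-e-1}\DD E_2).$$
Here $E_4\in\pD^{\geq1}$, and the support of $E_3$ has smaller
dimension, which is again even. The induction hypothesis for $E_3$ and
the octahedral axiom give the required triangle.

Let $0\to E'\to\ko_y\to E''\to0$ be exact in $\Per(Y)$. Away from $y$
we have $E'\cong E''[-1]$, so both objects vanish there by Lemma
\ref{lem:negative}. A perverse object with finite support is a sheaf.
Thus $E'=0$ or $E''=0$.
\end{proof}

From now on, $\pi:\kx\to B$ is any proper holomorphic submersion onto a
connected complex manifold.

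\begin{lem}\label{lem:open}
Let $\ke\in\Db(\kx)$. If its restriction $\ke_b$ to a fibre is perverse
and non-zero, then so is $\ke_u$ for all $u$ near $b$.
\end{lem}

\begin{proof}
Put $S_k(\ke):=\bigcup_{l\leq k}\Supp\,\kh^{-l}(\ke)$. By Nakayama's
lemma, $S_k(\ke_u)=S_k(\ke)\cap X_u$. The condition
$\ke_u\in\pD^{\leq0}$ means that $\dim S_k(\ke_u)\leq2k$ for all $k$.
Only finitely many $k$ have to be considered, so it is open by the
semicontinuity of the fibre dimension of a proper map. The same applies
to the relative dual of $\ke$.

By Lemma \ref{lem:negative}, $\Ext^k(\ke_b,\ke_b)=0$ for $k<0$. Near
$b$, the perfect complex $R\pi_*\RHom(\ke,\ke)$ is therefore
represented by a complex of free sheaves $M^0\to M^1\to\ldots$ in
non-negative degrees. The identity of $\ke$ defines a section of $M^0$
which does not vanish at $b$. It does not vanish at nearby points $u$
either, and so ${\rm id}_{\ke_u}\neq0$.
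\end{proof}

\subsection{Extending complexes from a very general fibre}

\begin{prop}\label{prop:extend}
For very general $b\in B$, every object of $\Db(X_b)$ is the
restriction of an object of $\Db(\pi^{-1}(U))$, where $U$ is a
neighbourhood of $b$ that depends on the object.
\end{prop}

\begin{proof}
By a \emph{family} we mean a connected complex manifold $S$ with a
holomorphic map $S\to B$ and an object $\ke\in\Db(\kx\times_BS)$. Its
\emph{members} are the restrictions $\ke_s$, $s\in S$. We will find
countably many families such that every object on every fibre of $\pi$
is a member of one of them.

This suffices. Indeed, the critical locus of $S\to B$ is a countable
union of submanifolds on which the map has constant rank less than
$\dim B$. So a very general $b$ is a regular value of all the maps
$S\to B$. Through each point over $b$ there is then a local section,
and we pull back $\ke$ along it.

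\smallskip

\noindent i) Generators. For a compact complex manifold $Y$, the
category $\Db(Y)$ is generated under shifts and cones by the objects
$R{\rm pr}_{2*}\ko_W$, where $M$ is a compact complex manifold and
$W\subset M\times Y$ is a closed complex subspace. To see this, we use
induction on the dimension of the support. By d\'evissage it is enough
to treat a torsion free sheaf $F$ on an irreducible and reduced
subspace $Y'\subset Y$. By \cite{Ro} and resolution of singularities,
there is a modification $\mu:\widetilde Y\to Y'$ with $\widetilde Y$
smooth such that $G:=\kh^0(\mu^*F)/\text{torsion}$ is locally free. The
cone of $F\to R\mu_*G$ has support of smaller dimension.

Let $M$ be the projective completion of the total space of $G^\vee$,
embedded in $M\times Y$ as the graph of the natural map. Let $W$ be the
first order neighbourhood of the zero section $\widetilde Y\subset M$.
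The exact triangle
$$R\mu_*G\to R{\rm pr}_{2*}\ko_W\to R{\rm pr}_{2*}\ko_{\widetilde Y}$$
proves the claim.

\smallskip

\noindent ii) Families of generators. There are countably many compact
differentiable manifolds, and the space of complex structures on each
of them is second countable in the $C^\infty$-topology. By Kuranishi's
theorem \cite{Ku}, all complex structures close to a given one occur in
a single holomorphic family. Hence countably many smooth proper
families ${\mathcal M}\to S$ contain all compact complex manifolds.

The relative Douady space of ${\mathcal M}\times\kx\to S\times B$ is
second countable \cite{Fu}. So it is a countable union of connected
locally closed submanifolds. Over each of them, push the structure
sheaf of the universal subspace forward along ${\mathcal M}$. By
flatness and the projection formula, this commutes with restriction to
points. We obtain countably many families which contain all the
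generators in i), on all fibres.

\smallskip

\noindent iii) Cones. Let $(S,\ke)$ and $(S',\ke')$ be two families. We
claim that the cones of all morphisms between their members lie in
countably many families. Cover $S\times_BS'$ by countably many connected
locally closed submanifolds on which all
$\dim\Ext^k(\ke_s,\ke'_{s'})$ are constant. Over these, the relative
Ext-sheaves are locally free and commute with restriction to points.
After refining the cover, we may assume that each piece $S''$ is Stein
and that the relative Ext-sheaf of degree zero is free on it. A basis
then lifts to morphisms $f_1,\ldots,f_m$ between the pull-backs of $\ke$
and $\ke'$. The cone of $\sum z_kf_k$ over $S''\times\CC^m$ is a family,
and these families prove the claim.

Starting with the families in ii) and repeatedly adding shifts and
cones, we obtain the required countable collection.
\end{proof}

\end{document}
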